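\documentclass[oneside,english]{amsart}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[Finite blocking on a non-meager set of pairs]{A classification of the real analytic metrics with the finite blocking property on a non-meager set of pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A pair of points in a Riemannian manifold is secure, or has the finite blocking property, if finitely many other points suffice to intercept all geodesics between them. We prove that on a closed real analytic Riemannian manifold a dense $G_{\delta}$ set of pairs is insecure, unless the manifold is finitely covered by a product of a flat torus, compact symmetric spaces, and manifolds all of whose geodesics are closed. In the exceptional cases almost every pair is secure. This dichotomy fails for $C^{\infty}$ metrics. We also show that, for any $C^{\infty}$ metric, a single secure pair forces the fundamental group to be virtually nilpotent. Hence a closed manifold without conjugate points is either flat or has no secure pair.
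\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$. Unless we say otherwise, geodesics have unit speed and positive length. Given $x,y\in M$, a set $P\subset M\setminus\{x,y\}$ that meets every geodesic from $x$ to $y$ is called a \emph{blocking set} for $(x,y)$. If there is a finite one, then $(x,y)$ has the \emph{finite blocking property}, and we call the pair \emph{secure}. Otherwise the pair is \emph{insecure}. The manifold is \emph{secure} if all pairs are secure, and \emph{totally insecure} if none is. We call $(M,g)$ a \emph{Besse manifold} if its geodesic flow is periodic. By \cite{Wa}, this is equivalent to all geodesics being closed.

M. Gerber and W.-K. Ku \cite{GK} posed the following problem.

\smallskip
\noindent\textbf{Question.} \emph{For which metrics $g$, and for which pairs $(x,y)$, does the finite blocking property hold?}
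\smallskip

They proved that for a generic metric, a generic pair is insecure. Our main result, proved in Section 3, determines exactly which real analytic metrics are the exceptions.

\begin{thm}\label{thm:main}
Let $(M,g)$ be a closed connected real analytic Riemannian manifold of dimension at least two. The following statements are equivalent.
\begin{enumerate}
\item[(a)] The set of secure pairs is not meager in $M\times M$.
\item[(b)] The set of secure pairs contains an open dense set of full measure.
\item[(c)] Some finite Riemannian cover of $M$ is a Riemannian product in which each factor is a flat torus, a symmetric space of compact type, or a Besse manifold.
\end{enumerate}
\end{thm}

No bound on the number of blocking points is assumed in (a), nor any regularity in their dependence on the pair. There is no assumption on curvature, conjugate points, or topology.

The non-flat factors in (c) have finite fundamental group (see \cite{Be} for Besse manifolds), and the derivative of the geodesic flow of such a product grows at most linearly. This gives the following corollary.

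\begin{cor}
Let $(M,g)$ be as in Theorem \ref{thm:main}. In each of the following cases there is a dense $G_{\delta}$ set of insecure pairs.
\begin{enumerate}
\item The metric is locally irreducible, and is neither Besse nor locally symmetric of compact type. This includes all surfaces that are neither flat nor Besse.
\item $M$ is aspherical and $g$ is not flat.
\item The geodesic flow has positive topological entropy, or a hyperbolic closed orbit.
\end{enumerate}
\end{cor}

Our second theorem, proved in Section 4, applies to smooth metrics. On many manifolds it answers the Question for every metric and every pair.

\begin{thm}\label{thm:group}
If a closed connected $C^{\infty}$ Riemannian manifold has one secure pair, then its fundamental group has polynomial growth, and so is virtually nilpotent. In particular, a closed manifold without conjugate points is either flat or totally insecure.
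\end{thm}

The closest earlier result to Theorem \ref{thm:main} is due to E. Gutkin and V. Schroeder \cite{GS}. They showed that flat manifolds are secure and that locally symmetric spaces of compact type satisfy (b). Our proof that (c) implies (b) is their midpoint argument; the new statement is that (a) implies (c). The last step of its proof uses holonomy in the manner of the rank rigidity theorems of \cite{EO} and \cite{MO}. There the existence of flats is a hypothesis, whereas most of our work goes into producing them. Examples of totally insecure analytic metrics on $S^{2}$ were found by Gerber and L. Liu \cite{GL}.

K. Burns and Gutkin \cite{BuG}, and J.-F. Lafont and B. Schmidt \cite{LS}, conjectured that secure manifolds are flat. Theorem \ref{thm:main} describes what happens under the much weaker hypothesis (a). It contains the analytic case of the conjecture: a non-flat manifold as in (c) has a continuum of geodesics of equal length between two of its points, and so is not secure \cite[Proposition 2.1]{LS}.

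Before Theorem \ref{thm:group}, virtual nilpotence was known when all pairs are secure with a uniform bound on the number of blocking points \cite{BuG}. Total insecurity was known for surfaces of genus at least two \cite{BaG}, and for manifolds with positive entropy and no conjugate points \cite{BuG,LS}. The alternative ``flat or totally insecure'' was proposed in \cite{BuG} as a consequence of a conjecture about entropy. Our proof does not use or settle that conjecture.

Analyticity cannot be dropped from Theorem \ref{thm:main}. The following example is a variant of the tori of revolution studied in \cite{BaG}.

\begin{example}
Give $\R^{2}/(2\Z\times\Z)$ the metric $da^{2}+f(a)^{2}d\theta^{2}$, where $f\ge1$ is smooth, nonconstant, of period $1$, and equal to $1$ for $|a|<1/4$. Let $x,y$ lie in the band $|a|<1/4$, on different parallels. By Clairaut's relation, a geodesic from $x$ to $y$ lifts to a graph $\theta(a)$ whose slope has period $1$ and is constant for $|a|<1/4$. This graph crosses an even number of the gaps between flat bands, so it passes through the Euclidean midpoint of its endpoints. Thus four points block $(x,y)$, and (a) holds. The torus is not flat, so (c) fails.
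\end{example}

We do not know whether (b) implies (c) for smooth metrics, or whether ``not meager'' can be replaced by ``of positive measure'' in (a).

Here is the plan of the proof. Under (a), the blocking points can be chosen to depend analytically on $(x,y)$ in an open set. The identities that they satisfy then extend from pairs of vectors on one orbit of the geodesic flow to the analytic closure of the set of such pairs. Differentiating these identities, we show that the Jacobi fields tangent to this closure are parallel. This restricts the holonomy group, and recurrence then gives (c).

\section{Some preliminary results}

In this section and the next, $(M,g)$ is real analytic. We write $p:SM\to M$ for the unit tangent bundle, $\varphi_{t}$ for the geodesic flow, $X$ for its generator, and $\gamma_{u}$ for the geodesic with initial vector $u$. Jacobi fields are always normal. The map $J\mapsto(J(t),J'(t))$ identifies the Jacobi fields along $\gamma$ with $T_{\gamma'(t)}SM/\R X$, compatibly with the flow. We say that $s$ and $t$ are \emph{nonconjugate} if no nonzero Jacobi field vanishes at both. A vector, or its geodesic, is \emph{recurrent} if it is recurrent in both time directions. By Poincar\'e recurrence, the recurrent vectors form a residual set.

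\begin{lem}\label{lem:select}
Let $N,N'$ be analytic manifolds and let $I\subset\R$ be open. Let $F:N\times I\to N'$ and $z_{1},\dots,z_{k}:N\to N'$ be analytic, with $\partial_{t}F$ nowhere zero. Suppose that for every $a\in N$ we have $F(a,t)=z_{j}(a)$ for some $t$ and $j$. Then each nonempty open subset of $N$ contains a nonempty open set on which $j$ can be taken constant and $t$ analytic.
\end{lem}

\begin{proof}
By Baire's theorem we may pass to an open set on which $j$ is fixed and $t$ lies in a fixed compact interval. At a point $a_{0}$ of this set, that interval contains finitely many solutions $t_{i}$. Near each $(a_{0},t_{i})$, solve one coordinate of the equation by the implicit function theorem, obtaining an analytic function $t_{i}(a)$. The closed sets $\{a:F(a,t_{i}(a))=z_{j}(a)\}$ cover a neighborhood of $a_{0}$, so one of them has interior.
\end{proof}

\begin{lem}\label{lem:besse}
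Let $N$ be a complete connected analytic Riemannian manifold of dimension at least two, and let $h$ be an isometry of $N$. Suppose that for each $u$ in a nonempty open subset of $SN$ there is $T\ne0$ with $\varphi_{T}u=dh(u)$. Then $N$ is compact and Besse.
\end{lem}

\begin{proof}
By Lemma \ref{lem:select}, we may take $T$ analytic in $u$ on a connected open set. The first variation formula gives $dT=\langle dh(u),dh\circ dp\rangle-\langle u,dp\rangle=0$. Since $SN$ is connected, $\varphi_{T}=dh$ everywhere. Applying this to $-u$ gives $\varphi_{-T}=dh$. Hence $\varphi_{2T}$ is the identity.
\end{proof}

The next lemma shows that blocking points can be chosen analytically.

\begin{lem}\label{lem:maps}
Suppose the set of secure pairs is not meager. Then there are a nonempty open set $U\subset M\times M$, disjoint from the diagonal, and analytic maps $z_{1},\dots,z_{k}:U\to M$ such that $\{z_{1}(x,y),\dots,z_{k}(x,y)\}$ is a blocking set for every $(x,y)\in U$.
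\end{lem}

\begin{proof}
Consider the map $TM\to M\times M$ that sends $v\in T_{x}M$ to $(x,\exp v)$. Its critical values form a countable union of compact null sets. Thus the set $\mathcal{R}$ of regular values off the diagonal is residual. Choose countably many analytic local inverses $v_{i}(x,y)$ whose images cover the regular points, and put $\sigma_{i}(x,y;a)=\exp(av_{i}(x,y))$.

We define a countable family $\mathcal{Z}$ of analytic maps from open subsets of $M\times M$ to $M$. First, it contains $\sigma_{i}(\,\cdot\,;a)$ for all $i$ and all rational $a$. Next, suppose $\sigma_{i}(x,y;a)=\sigma_{j}(x,y;b)$, with linearly independent velocities. The squared distance between these two points has a nondegenerate minimum in $(a,b)$. This critical point continues uniquely and analytically to nearby pairs. Hence all nearby intersections are given by a single analytic map of $(x,y)$. Countably many such maps account for all these intersections, and we add them to $\mathcal{Z}$.

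Let $(x,y)\in\mathcal{R}$ be secure, and let $z_{0}$ belong to a minimal finite blocking set. If geodesics from $x$ to $y$ pass through $z_{0}$ in two independent directions, then $z_{0}=z(x,y)$ for some $z\in\mathcal{Z}$. Otherwise, all those that pass through $z_{0}$ share an arc around $z_{0}$, and we can replace $z_{0}$ by a point $\sigma_{i}(x,y;a)$ of this arc with $a$ rational. So $(x,y)$ is blocked by the values of finitely many maps in $\mathcal{Z}$.

There are countably many finite subsets of $\mathcal{Z}$. One of them therefore blocks a dense subset of some nonempty open set $U$. Shrink $U$ so that these maps are defined on $U$ and never take the values $x$ or $y$, and so that $x\ne y$ on $U$. A geodesic with endpoints in $U$ is a limit of geodesics with nonconjugate endpoints. Each of these is a limit of geodesics with endpoints in the dense subset. By continuity, it is blocked.
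\end{proof}

We now construct first integrals whose level sets are the analytic closure of the orbit relation. This is a local analytic counterpart of Rosenlicht's theorem on generic orbits \cite{Ro}.

\begin{lem}\label{lem:closure}
Each nonempty open subset of $SM$ meets a flow-invariant open set $\Omega$ carrying a flow-invariant analytic submersion $\pi:\Omega\to\R^{2n-1-r}$, for some $r\ge1$, with the following property. Put
\[
\cO=\{(u,\varphi_{t}u):u\in\Omega,\ t\in\R\},\qquad R=\{(u,w)\in\Omega\times\Omega:\pi(u)=\pi(w)\}.
\]
If an analytic function on $R$, defined near a point $q\in\cO$, vanishes on $\cO$ near $q$, then it vanishes on $R$ near $q$.
\end{lem}

\begin{proof}
For the moment, let $\cO$ be the orbit relation on all of $SM$. For $q\in\cO$, consider the germs at $q$ of analytic functions on $SM\times SM$ that vanish on $\cO$. Let $Z_{q}$ be the common kernel of their differentials. The maps $\varphi_{a}\times\varphi_{b}$ preserve $\cO$, so $\dim Z_{(u,w)}=\dim Z_{(u,u)}$. This dimension is upper semicontinuous in $u$. Hence it is constant near some vector $v$ in the given open set.

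Choose a maximal family of such germs at $(v,v)$ with independent differentials, and let $R'$ be their zero set. Near $(v,v)$, the manifold $R'$ contains $\cO$, and $T_{q}R'=Z_{q}$ for $q\in\cO$ by dimension. If an analytic function on an open subset of $R'$ vanishes on $\cO$, then so does its derivative along any analytic vector field on $R'$. By induction it vanishes to infinite order at the points of $\cO$. So $R'$ has the required vanishing property.

The space $Z_{(w,w)}$ contains the tangent space of the diagonal. Thus $\cK_{w}=\{\xi:(0,\xi)\in Z_{(w,w)}\}$ defines an analytic distribution near $v$. It contains $X$, and if its rank is $r$, then $\dim R'=2n-1+r$. By invariance, $0\times\cK_{w}\subset T_{(u,w)}R'$ for $(u,w)\in\cO$. By the vanishing property, this holds on all of $R'$ near $(v,v)$. So the fibers of the submersion $R'\to SM$, $(u,w)\mapsto u$, are integral manifolds of $\cK$, and the fiber over $u$ passes through $u$.

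It follows that $\cK=\ker d\pi$ for an analytic submersion $\pi$ on a neighborhood $W$ of $v$, and that $R'\cap(W\times W)=\{\pi(u)=\pi(w)\}$ if $W$ is small. In particular, $\pi$ takes equal values at points of $W$ on the same orbit. We extend $\pi$ by invariance to $\Omega=\bigcup_{t}\varphi_{t}W$. The maps $\varphi_{a}\times\varphi_{b}$ carry the vanishing property to every point of $\cO\cap(\Omega\times\Omega)$.
\end{proof}

Fix such $\Omega$ and $\pi$. A \emph{fiber} will mean a fiber of $p\times p:R\to M\times M$. For a geodesic $\gamma$ tangent to $\Omega$, let $K$ be the $(r-1)$-dimensional space of Jacobi fields annihilated by $d\pi$, and put $K(t)=\{\kappa(t):\kappa\in K\}$. Modulo the two flow directions, the tangent space of $R$ at $q=(\gamma'(s),\gamma'(t))$ consists of the pairs $(J,J+\kappa)$, with $J$ a Jacobi field and $\kappa\in K$.

Suppose $s$ and $t$ are nonconjugate. Then $R\to M\times M$ is a submersion at $q$. Let $V(s,t)$ be the germ at $q$ of the fiber. For $\kappa\in K$, define a Jacobi field $J_{\kappa}$ and two vectors by
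\begin{equation}\label{eq:Jk}
\begin{aligned}
J_{\kappa}(s)&=0, & (J_{\kappa}+\kappa)(t)&=0,\\
e_{1}(\kappa)&=J_{\kappa}'(s),\qquad & e_{2}(\kappa)&=(J_{\kappa}+\kappa)'(t).
\end{aligned}
\end{equation}
Then $\kappa\mapsto(e_{1}(\kappa),e_{2}(\kappa))$ identifies $K$ with $T_{q}V(s,t)$.

We will continue identities through conjugate points by the following observation. Suppose an analytic system of equations, and a base solution, depend analytically on $t\in\R$, and the implicit function theorem applies except at a discrete set of $t$. Then, by Cramer's rule, the Taylor coefficients of the implicit function are meromorphic in $t$.

\begin{lem}\label{lem:cone}
Let $q=(u_{0},w_{0})=(\gamma'(s),\gamma'(t_{0}))$, where $s$ and $t_{0}$ are nonconjugate, and let $x=\gamma(s)$. Let $G$ be an analytic map defined near $u_{0}$ in $S_{x}M$. Suppose that, near $q$, the map $(u,w)\mapsto G(u)$ is constant on each fiber over $\{x\}\times M$. Then $G$ is constant near $u_{0}$ on the great sphere $S_{x}M\cap(\R u_{0}+K(s))$.
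\end{lem}

\begin{proof}
We take $s=0$, use a chart in the target of $G$, and extend $G$ by $G(\xi)=G(\xi/|\xi|)$. Given $\kappa\in K$, choose an analytic family of geodesics $\gamma_{\sigma}$ with $\gamma_{0}=\gamma$, with $\pi(\gamma_{\sigma}')$ constant, and with variation field $\kappa$. Away from the nonzero times conjugate to $0$, and for small $\sigma$, define $\xi(\sigma,t)\in T_{x}M$ by
\[
\exp_{x}\xi(\sigma,t)=\gamma_{\sigma}(t),\qquad\xi(0,t)=tu_{0}.
\]
For $(\sigma,t)$ near $(0,t_{0})$, the geodesic determined by $\xi(\sigma,t)$ gives a point of $\cO$ near $q$. This point is in the same fiber as $(u_{0},\gamma_{\sigma}'(t))\in R$. Hence
\begin{equation}\label{eq:G}
G(\xi(\sigma,t)/t)=G(u_{0}).
\end{equation}
The Taylor coefficients in $\sigma$ of the left side are meromorphic in $t\in\R$. So (\ref{eq:G}) also holds near $(0,t)$ for small $t\ne0$. Now $\xi(t\sigma,t)/t$ is analytic near $(0,0)$, and equals $u_{0}+\sigma\kappa(0)$ at $t=0$. Therefore $G(u_{0}+\sigma\kappa(0))=G(u_{0})$ for small $\sigma$. Since $\kappa$ is arbitrary and $G$ is analytic, the lemma follows.
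\end{proof}

Our last lemma concerns curves in Euclidean spaces.

\begin{lem}\label{lem:curves}
Let $A:E_{1}\to E_{0}$ and $B:E_{2}\to E_{0}$ be linear isomorphisms of Euclidean spaces. Let $u,m,w$ be regular analytic curves of unit vectors in $E_{1},E_{0},E_{2}$, respectively. Suppose that
\[
Au=\alpha m,\qquad Bw=\beta m,\qquad A^{*}m'=(1-\lambda)u',\qquad B^{*}m'=\lambda w'
\]
for analytic functions $\alpha,\beta,\lambda$. Then $\alpha$, $\beta$, and $\lambda$ are constant.
\end{lem}

\begin{proof}
None of $\alpha,\beta,\lambda,1-\lambda$ can vanish. Put $Q=BB^{*}$ and $b=\lambda\beta$. Differentiating $Bw=\beta m$ gives
\begin{equation}\label{eq:Q}
(Q-b)m'=\lambda\beta'm.
\end{equation}
Differentiate (\ref{eq:Q}) and take the inner product with $m'$. Since
\[
\langle(Q-b)m'',m'\rangle=\lambda\beta'\langle m'',m\rangle=-\lambda\beta'|m'|^{2},
\]
we get $b'=-2\lambda\beta'$. Thus $\lambda\beta^{3}$ is a nonzero constant. By symmetry, so is $(1-\lambda)\alpha^{3}$. It is therefore enough to show that $\beta$ is constant.

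Suppose it is not. Then $b$, which is a constant multiple of $\beta^{-2}$, can be used as the parameter on a subinterval where it avoids the eigenvalues $b_{i}>0$ of $Q$. We have $\lambda^{2}=Cb^{3}$ with $C\ne0$, and (\ref{eq:Q}) becomes $2(Q-b)\,dm/db=-m$. So the coordinates of $m$ in an eigenbasis are constant multiples of $\sqrt{b_{i}-b}$.

Continue $m$ along a path in the complex $b$-plane that ends at $0$ and avoids the $b_{i}$. The continuation is holomorphic at $0$. The same is then true of $\alpha^{-2}$, which is a quadratic form in $m$, and of $(1-\lambda)^{2}$, which is a constant multiple of $\alpha^{-6}$. Hence it is true of $2\lambda=1+\lambda^{2}-(1-\lambda)^{2}$. But $Cb^{3}$ has no holomorphic square root at $0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Baire's theorem shows that (b) implies (a).

To see that (c) implies (b), call a pair \emph{good} if the constant speed geodesics $[0,1]\to M$ joining it have only finitely many midpoints. A good pair $(x,y)$ is secure, because every geodesic from $x$ to $y$ contains one whose interior avoids $x$ and $y$. All pairs in a flat torus are good. For a Besse manifold $N$ of period $T$, consider the endpoint map $SN\times(\R/T\Z)\to N\times N$. For a symmetric space $N$ of compact type, consider the map $(F,x,y)\mapsto(x,y)$, where $F$ is a maximal flat torus and $x,y\in F$. In both cases the domain is a compact manifold of dimension $2\dim N$. So the regular values form an open set of full measure. Each has finitely many preimages, and each preimage accounts for finitely many midpoints. Finally, a pair in a product is good if its components are, and a pair is good if all its lifts to a finite cover are. This proves (b).

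From now on we assume (a). Take $U$ and $z_{1},\dots,z_{k}$ from Lemma \ref{lem:maps}. Choose $\Omega$ and $\pi$ from Lemma \ref{lem:closure} so that the open set
\[
\mathcal{U}=\{(u,L)\in\Omega\times\R:(\gamma_{u}(0),\gamma_{u}(L))\in U\}
\]
is nonempty. Statement (c) follows from the next two claims. Here \emph{horizontal} refers to the Levi-Civita connection, so $\ker d\pi$ is horizontal along an orbit exactly when $K$ consists of parallel fields.

\begin{claim}\label{cl:parallel}
Either $M$ is Besse, or $\ker d\pi$ is horizontal on a nonempty flow-invariant open subset of $\Omega$.
\end{claim}

\begin{claim}\label{cl:split}
In the second case, (c) holds.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:parallel}]
If $r=1$, then $\ker d\pi=\R X$ is horizontal. So we assume $r\ge2$. The argument has six steps, and the two endpoints of a geodesic play symmetric roles in it.

\smallskip
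\emph{Step 1: One blocking point suffices.} For $(u,L)\in\mathcal{U}$, write $w=\varphi_{L}u$, $x=p(u)$, and $y=p(w)$. By Lemma \ref{lem:select}, each nonempty open subset of $\mathcal{U}$ contains a nonempty open set on which $0$ and $L$ are nonconjugate and
\[
\gamma_{u}(\tau(u,L))=z(x,y),
\]
where $\tau$ is analytic and $z$ is one of the $z_{j}$. We call such a set a \emph{sheet}. Let $A$ and $B$ be the differentials of $z$ with respect to $x$ and $y$, and put $m=\varphi_{\tau}u$. Sliding the endpoints along the geodesic gives
\begin{equation}\label{eq:ab}
Au=\alpha m,\qquad Bw=\beta m
\end{equation}
for some functions $\alpha,\beta$. Varying the geodesic gives
\begin{equation}\label{eq:Y}
Y(\tau)\equiv AY(0)+BY(L)\pmod{m}
\end{equation}
for every Jacobi field $Y$.

After shrinking, a sheet is of one of five types. In the first four, $m$ is given throughout by one of the formulas
\begin{equation}\label{eq:mu}
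\pm Au/|Au|,\qquad\pm Bw/|Bw|.
\end{equation}
In the fifth, $\alpha=\beta=0$ throughout. Then $z$ does not move when the endpoints slide, so we may also require $\tau$ to be conjugate to neither $0$ nor $L$. By (\ref{eq:Y}), this gives $\ker A=\R u$ and $\ker B=\R w$.

The map $(u,L)\mapsto(u,w)$ takes $\mathcal{U}$ onto a relatively open subset of $\cO$, in which the images of these sheets are dense. There are finitely many choices of $z$ and of the type. For one such choice, the images are therefore dense in a nonempty relatively open subset of $\cO$. Fix this choice, and keep only the parts of its sheets that map into that subset. Let $\cP$ be the union of their images. Lemma \ref{lem:closure} gives the following principle.

\smallskip
\noindent(D) \emph{An analytic identity on $R$ that holds on a dense subset of $\cP$ near a point $q\in\cP$ holds on $R$ near $q$.}
\smallskip

The chosen type is not the fifth. Otherwise (D) gives $Au=0$ and $Bw=0$ on $R$ near $q$, while $A$ and $B$ have rank at least $n-1$ there. The fibers near $q$ would be finite, contrary to $r\ge2$.

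Thus one of the formulas (\ref{eq:mu}) defines an analytic map $m=\mu(u,w)\in S_{z(x,y)}M$ on $R$ near $\cP$. By (D), equations (\ref{eq:ab}) hold on $R$ near $\cP$, with analytic $\alpha,\beta$, and so do
\begin{equation}\label{eq:inv}
\pi(\mu(u,w))=\pi(u),\qquad d\mu(X,0)=\alpha X,\qquad d\mu(0,X)=\beta X.
\end{equation}
We always consider a point of $\cP$ together with a sheet through it. We write the point as $(\gamma'(s),\gamma'(t))$, with $m=\gamma'(\tau)$. Then $\tau=\tau(s,t)$ is analytic, $\partial_{s}\tau=\alpha$, and $\partial_{t}\tau=\beta$. Since $z\ne x,y$, we have $\tau\ne s,t$.

\smallskip
\emph{Step 2: Linearization.} By (\ref{eq:inv}), $\mu$ induces a map between local spaces of orbits. At a point of $\cP$, the differential of this map sends each pair $(J,J+\kappa)$ to a Jacobi field along $\gamma$, and it does not change when $s$ and $t$ slide. It sends $(J,J)$ to $J$, because such pairs are tangent to the sheet. By the first identity in (\ref{eq:inv}), it therefore has the form
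\[
(J,J+\kappa)\mapsto J+\Theta\kappa,
\]
where $\Theta$ is a linear map \emph{from $K$ to itself}, locally independent of $(s,t)$.

The point $z$ is fixed along the fiber $V(s,t)$. Hence
\begin{equation}\label{eq:tau}
(J_{\kappa}+\Theta\kappa)(\tau)=0,
\end{equation}
and the derivative of $m$ along the fiber in the direction $\kappa$ is $e_{0}(\kappa):=(J_{\kappa}+\Theta\kappa)'(\tau)$. Differentiating (\ref{eq:ab}) along the fiber gives
\begin{equation}\label{eq:forward}
Ae_{1}(\kappa)\equiv\alpha e_{0}(\kappa),\qquad Be_{2}(\kappa)\equiv\beta e_{0}(\kappa)\pmod{m}.
\end{equation}
We also have the adjoint relations
\begin{equation}\label{eq:adjoint}
A^{*}e_{0}(\kappa)=e_{1}(\kappa-\Theta\kappa),\qquad B^{*}e_{0}(\kappa)=e_{2}(\Theta\kappa).
\end{equation}
To prove the second, use the constant Wronskian $\omega(J,Y)=\langle J',Y\rangle-\langle J,Y'\rangle$. If $Y(s)=0$, then $\omega(J_{\kappa},Y)=\omega(J_{\Theta\kappa},Y)=0$. By (\ref{eq:Y}), (\ref{eq:tau}), and (\ref{eq:Jk}),
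\[
\langle e_{0}(\kappa),BY(t)\rangle=\omega(J_{\kappa}+\Theta\kappa,Y)=\omega(J_{\Theta\kappa}+\Theta\kappa,Y)=\langle e_{2}(\Theta\kappa),Y(t)\rangle.
\]
Here $Y(t)$ is an arbitrary vector orthogonal to $w$. Both sides of the desired relation are orthogonal to $w$, by (\ref{eq:ab}), so it follows. For the first relation take $Y(t)=0$. Then $\langle e_{0}(\kappa),AY(s)\rangle$ and $\langle e_{1}(\kappa-\Theta\kappa),Y(s)\rangle$ both equal $-\omega(\kappa-\Theta\kappa,Y)$.

\smallskip
\emph{Step 3: If $\alpha\beta=0$ on $\cP$, then $M$ is Besse.} By (D) and symmetry, we may assume that $\alpha=0$ on $R$ near some $q=(u_{0},w_{0})\in\cP$. At points of $\cP$ near $q$, (\ref{eq:forward}) and (\ref{eq:adjoint}) show that $e_{1}(\kappa-\Theta\kappa)$ is orthogonal to $e_{1}(K)$, and so is zero. By (\ref{eq:Jk}), $(\kappa-\Theta\kappa)(t)=0$. Since $t$ can slide, $\Theta$ is the identity.

This says that the derivative of $\mu$ along the sets $\{w=\mathrm{const}\}\subset R$ is a multiple of $X$. By (D), the same holds on $R$ near $q$. Each of these sets is locally connected and meets the sheet through $q$. Thus
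\[
\mu(u,w)=\varphi_{c(u,w)}w,
\]
where $c$ is analytic and close to $\tau-t\ne0$.

Slide $q$ so that some $\kappa\in K$ vanishes at neither $s$ nor $t$. Then $e_{2}(\kappa)\ne0$, since otherwise $\kappa=-J_{\kappa}$ would vanish at $s$. So through each point of $R$ near $q$ there is a curve in the fiber along which $w$ has nonzero derivative. Along this curve $\exp_{y}(cw)=z(x,y)$ is constant. Hence $c(u,w)$ is conjugate to $0$ along $\gamma_{w}$. Conjugate times are discrete, so $c$ depends only on $w$.

The map $G(w)=\gamma_{w}(c(w))$ equals $z(x,y)$, so it is constant on fibers. Apply Lemma \ref{lem:cone}, with the endpoints exchanged, at the points of the sheet near $q$. For each $w$ near $w_{0}$, it shows that $G$ is constant on an arc of a great circle through $w$. By the Gauss lemma, $c$ is constant on this arc. By analyticity, all geodesics with initial vector on the great circle meet at time $c(w)$. The circle contains $-w$, so
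\[
\gamma_{w}(-c(w))=\gamma_{w}(c(w)).
\]
Replace $w$ by $\varphi_{a}w$ and differentiate at $a=0$. This gives $(1-Xc)\gamma_{w}'(-c)=(1+Xc)\gamma_{w}'(c)$. Comparing lengths, we get $Xc=0$, so $\gamma_{w}$ is closed. By Lemma \ref{lem:besse}, $M$ is Besse.

\smallskip
\emph{Step 4: The shape of the fibers.} We may now assume that $\alpha\beta\ne0$ at some $q\in\cP$. Since $\tau$ moves when either endpoint slides, we may also assume that $\tau$ is conjugate to neither $s$ nor $t$. Then $A$ and $B$ are invertible, by (\ref{eq:ab}) and (\ref{eq:Y}). We work in a small neighborhood of $q$ in $R$.

On a fiber $V$, each of $u,m,w$ determines the other two analytically, by (\ref{eq:ab}). So these three maps embed $V$ in the unit spheres at $x,z,y$. Denote their images by $V_{1},V_{0},V_{2}$, respectively. By (\ref{eq:adjoint}) and (D), there is an analytic field $\Theta$ of endomorphisms of the tangent spaces of the fibers, extending the one on $\cP$, such that
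\[
A^{*}dm=du\circ(1-\Theta),\qquad B^{*}dm=dw\circ\Theta\qquad\text{on }TV.
\]
Neither $0$ nor $1$ is an eigenvalue of $\Theta$. Moreover,
\[
\langle dw(\Theta\xi),dw(\eta)\rangle=\langle dm(\xi),B\,dw(\eta)\rangle=\beta\langle dm(\xi),dm(\eta)\rangle,
\]
so $\Theta$ is self-adjoint for the metric $|dw|^{2}$. On a dense open subset of $V$, the tangent bundle is thus locally spanned by analytic eigenvector fields. Lemma \ref{lem:curves} applies to their integral curves. We conclude that \emph{$\alpha$ and $\beta$ are constant on each fiber}. Consequently,
\begin{equation}\label{eq:linear}
V_{1}=\alpha A^{-1}V_{0},\qquad V_{2}=\beta B^{-1}V_{0},\qquad BB^{*}dm=\beta\,dm\circ\Theta.
\end{equation}

For a submanifold $N$ of a unit sphere and a tangent vector $e\ne0$, put
\[
\rho(N,e)=|e|^{4}/|\II(e,e)|^{2}\in(0,1],
\]
where $\II$ is the second fundamental form of $N$ in the ambient Euclidean space. We assert that if $\Theta\xi=\lambda\xi$ and $\xi\ne0$, then
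\begin{equation}\label{eq:radius}
\lambda\,\rho(V_{2},dw(\xi))=\beta\,\rho(V_{0},dm(\xi)).
\end{equation}
By (\ref{eq:linear}), the eigenvalues of $\beta\Theta$ are eigenvalues of $BB^{*}$, so they are constant on $V$. Hence $e=dm(\xi)$ is tangent to a curve in $V_{0}$ whose velocity stays in the eigenspace $E=\ker(BB^{*}-\lambda\beta)$. Its acceleration also lies in $E$. The tangent space of $V_{0}$ is invariant under $BB^{*}$, so the normal component $\II(e,e)$ lies in $E$ as well. For $e'\in E$ and any $e''$, we have
\[
\langle\beta B^{-1}e',\beta B^{-1}e''\rangle=(\beta/\lambda)\langle e',e''\rangle.
\]
Thus $\beta B^{-1}\II(e,e)$ is normal to $V_{2}$, and it is the value of the second fundamental form of $V_{2}$ on $dw(\xi)=\beta B^{-1}e$. Taking lengths gives (\ref{eq:radius}).

\smallskip
\emph{Step 5: A fixed point argument along the geodesic.} Let $(\gamma'(s),\gamma'(t_{0}))\in\cP$ be near $q$, with $\gamma$ recurrent. Such points are dense in $\cP$ near $q$. Let $\kappa\in K$ be an eigenvector of $\Theta$, with eigenvalue $\lambda$. Exchanging the endpoints replaces $\lambda$ by $1-\lambda$, so we may assume $\lambda>0$. We keep $s$ fixed and let $t$ range over all of $\R$.

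For $t$ nonconjugate to $s$, the kernel of $e_{2}$ consists of the fields in $K$ that vanish at $s$. This kernel is trivial for $t=t_{0}$, hence for all such $t$. So the fiber $V(s,t)$ always embeds as a germ of a submanifold $V_{2}(s,t)\subset S_{\gamma(t)}M$. Using (\ref{eq:Jk}) for the pair $(s,t)$, define
\[
\zeta(t)=e_{1}(\kappa)\in T_{\gamma(s)}M,\qquad\rho(t)=\rho(V_{2}(s,t),e_{2}(\kappa)).
\]
The fiber is cut out by the equation $\pi(u)=\pi(w)$, which has full rank when $s$ and $t$ are nonconjugate. Thus $\zeta$ and $\rho$ are meromorphic on $\R$. Since $\rho$ is bounded, it is analytic.

Whenever $\gamma'(t)$ is close to $\gamma'(t_{0})$, the fiber $V(s,t)$ is close to $V(s,t_{0})$, and so $\rho(t)$ is bounded below by a positive constant. By recurrence, the integral of $\rho$ diverges in both directions. Hence any primitive $\ell$ of $\rho$ is an increasing analytic homeomorphism of $\R$.

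For $t$ near $t_{0}$, the map $(u,w)\mapsto(u,\mu(u,w))$ takes $V(s,t)$ into $V(s,\tau)$, by (\ref{eq:inv}). It is a local diffeomorphism, by dimension. Thus $V_{0}=V_{2}(s,\tau)$. By (\ref{eq:tau}), the field $J_{\kappa}$ for the pair $(s,t)$ equals the field $J_{\lambda\kappa}$ for the pair $(s,\tau)$. Together with (\ref{eq:radius}), this gives
\[
\lambda\zeta(\tau)=\zeta(t),\qquad\rho(\tau)\,\partial_{t}\tau=\lambda\rho(t).
\]
Since $\lambda\ne1$, we can choose the additive constant in $\ell$ so that $\ell(\tau)=\lambda\ell(t)$ near $t_{0}$.

Consider the entire curve $\mathcal{C}=\{(t,\tau)\in\R^{2}:\ell(\tau)=\lambda\ell(t)\}$. It is the graph of a homeomorphism of $\R$. Near each of its points, analytic changes of the variables $t$ and $\tau$ put it in the form $a^{i}=b^{j}$, with $i,j$ odd. There it has the one-to-one analytic parametrization $(a,b)=(\sigma^{j},\sigma^{i})$. So the meromorphic identity $\lambda\zeta(\tau)=\zeta(t)$ propagates along all of $\mathcal{C}$.

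Let $t_{*}$ be the zero of $\ell$, and choose a coordinate $a$ at $t_{*}$ with $\ell=a^{i}$. Near $(t_{*},t_{*})$ the identity reads $\lambda\zeta(\lambda^{1/i}a)=\zeta(a)$. Since $\lambda>0$ and $\lambda\ne1$, the only term in the Laurent series of $\zeta$ is a multiple of $a^{-i}$. Therefore $\ell\zeta$ is a constant vector $\zeta_{0}$ on $\R$. By (\ref{eq:Jk}), the Jacobi field $Y$ with $Y(s)=0$ and $Y'(s)=\zeta_{0}$ satisfies $Y(t)=-\ell(t)\kappa(t)$ for all $t$. We have shown that
\begin{equation}\label{eq:lk}
\ell\kappa\text{ is a Jacobi field.}
\end{equation}
Whether or not the endpoints were exchanged, (\ref{eq:lk}) gives
\[
J_{\kappa}=-\frac{\ell-\ell(s)}{\ell(t_{0})-\ell(s)}\,\kappa.
\]
Hence $e_{1}(\kappa)$ is a multiple of $\kappa(s)$. The eigenvectors span $K$, and $e_{1}$ is injective, so $e_{1}(K)=K(s)$.

\smallskip
\emph{Step 6: The fields in $K$ are parallel.} Put $D_{u}=dp(\ker d\pi_{u})$, so that $D_{\gamma'(s)}=\R\gamma'(s)+K(s)$. For $(u,w)$ near $q$ this space has dimension $r$, since $e_{2}$ is injective at $q$. By Step 5 and (D),
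\[
T_{u}V_{1}=D_{u}\cap u^{\perp}
\]
on $R$ near $q$. The right side does not depend on $y$.

Fix a point of $\cP$ as in Step 5, and let $x=\gamma(s)$. As $y$ varies, the manifolds $V_{1}$ cover a neighborhood of $\gamma'(s)$ in $S_{x}M$, and they are integral manifolds of one analytic distribution. So they are the level sets of a local analytic submersion $G$. By Lemma \ref{lem:cone} and dimension, the one through $\gamma'(s)$ is an open piece of a great sphere. By (\ref{eq:linear}), so is the corresponding $V_{2}$.

This remains true when the endpoints slide. Thus $\rho=1$ in Step 5, for either choice of the fixed endpoint. By (\ref{eq:lk}), both $\kappa(t)$ and $t\kappa(t)$ are Jacobi fields, so $\kappa'=0$. The recurrent geodesics are dense in the sheet through $q$. By continuity, $K$ consists of parallel fields along an open set of geodesics.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:split}]
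We shrink $\Omega$ so that $\cK=\ker d\pi$ is horizontal on all of it.

\smallskip
\emph{Step 1: Holonomy.} If $f$ is an analytic first integral on $\Omega$, then $df$ annihilates $\cK$, by Lemma \ref{lem:closure} applied to $f(u)-f(w)$. Extend $\pi$ and $\cK$ by scaling to the cone over $\Omega$ in $TM$. The symplectic complement $\cK^{\omega}$ is spanned by the Hamiltonian vector fields of the energy and of the components of $\pi$. The Poisson brackets of these functions are homogeneous analytic first integrals, so their Hamiltonian fields again lie in $\cK^{\omega}$. Thus $\cK^{\omega}$ is involutive.

The horizontal distribution is Lagrangian and contains $\cK$, so it is contained in $\cK^{\omega}$. Let $\mathfrak{h}$ denote the holonomy algebra. For an analytic metric it is spanned by the curvature tensor and its covariant derivatives \cite[II.10 and III.9]{KN}. So the iterated brackets of horizontal fields at $v$ span a space containing the vertical vectors $\mathfrak{h}v$. These vectors therefore lie in $\cK^{\omega}$, which means that
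\begin{equation}\label{eq:normal}
dp(\cK_{v})\subset\nu_{v}:=(\mathfrak{h}v)^{\perp}.
\end{equation}

Let $\widetilde{M}=\R^{d}\times M_{1}\times\dots\times M_{l}$ be the de Rham decomposition of the universal cover, and let $\Gamma$ be the deck group. By the Berger--Simons theorem \cite{Si}, each $M_{i}$ either has holonomy transitive on the unit sphere, or is a symmetric space of rank at least two. Call $v\in S\widetilde{M}$ \emph{regular} if its components $v_{i}\in TM_{i}$ are nonzero, and are regular in the factors of the second kind. The regular vectors form an open dense set.

For regular $v$, the space $\nu_{v}$ is tangent to a totally geodesic flat. This flat is the product of $\R^{d}$, the geodesics tangent to $v_{i}$ in the factors of the first kind, and the maximal flats tangent to $v_{i}$ in the others. For $\eta\in\nu_{v}$, let $\Pi_{\eta}v$ be the parallel translate of $v$ along $\exp(a\eta)$, $0\le a\le1$. The sets $\mathcal{F}_{v}=\{\Pi_{\eta}v:\eta\in\nu_{v}\}$ foliate the regular set. We lift $\pi$ to $S\widetilde{M}$. By (\ref{eq:normal}), its level sets are tangent to this foliation.

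\smallskip
\emph{Step 2: Closing up.} Fix a small open set $W$ of regular vectors over $\Omega$, on which the $|v_{i}|$ are bounded away from zero. Let $\Gamma'\subset\Gamma$ have finite index, let $W'\subset W$ be open and nonempty, and let $j_{0}>0$. We assert that there are $h\in\Gamma'$ and an integer $j\ge j_{0}$ such that, for all $v$ in a nonempty open subset of $W'$,
\begin{equation}\label{eq:closing}
dh(v)=\Pi_{\eta}v\quad\text{for some }\eta\in\nu_{v}\text{ with }|\eta-jv|\le1.
\end{equation}
Suppose $v\in W'$ is recurrent modulo $\Gamma'$. Then there are large $t$ and $h\in\Gamma'$ with $dh^{-1}(\varphi_{t}v)$ arbitrarily close to $v$. This vector lies in the same level set of $\pi$ as $v$, so it equals $\Pi_{\xi}v$ with $\xi$ small. Hence $dh(v)=\Pi_{\eta}v$ with $|\eta-tv|$ small, and (\ref{eq:closing}) holds for an integer $j$ nearest to $t$. For fixed $h$ and $j$, condition (\ref{eq:closing}) is closed in $v$. These countably many closed sets cover a residual subset of $W'$, so one of them has interior.

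\smallskip
\emph{Step 3: The factors.} Take $\Gamma'$ preserving each factor, and $j_{0}$ large. If $M_{i}$ is of the first kind, the $M_{i}$-component of $\eta$ in (\ref{eq:closing}) is a positive multiple of $v_{i}$. Lemma \ref{lem:besse}, applied to the $M_{i}$-component of $h$, shows that $M_{i}$ is compact and Besse.

Suppose that some $M_{i}$ is symmetric of noncompact type. Choose $v\in W$ recurrent modulo $\Gamma$. Along $\gamma_{v}$ there is a Jacobi field $J=e^{-at}E$, with $a>0$ and $E\ne0$ parallel. The quantity $d\pi(J(t),J'(t))$ is constant, and it tends to zero along the return times. Thus $J\in K$, although $J$ is not parallel. This contradiction shows that every factor of the second kind is of compact type. In particular, $C=M_{1}\times\dots\times M_{l}$ is compact.

\smallskip
\emph{Step 4: The finite cover.} If $d=0$, we are done. Otherwise, $\Gamma$ projects to a discrete cocompact group of isometries of $\R^{d}$. By Bieberbach's theorem, we can choose $\Gamma'$ to act on $\R^{d}$ by translations. Let $h$ satisfy (\ref{eq:closing}) on a nonempty open set $W''$. We show that its component $h_{C}\in\mathrm{Isom}(C)$ has finite order.

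Translations of $\R^{d}$ preserve every leaf $\mathcal{F}_{v}$. So $h_{C}$ belongs to the group $H$ of isometries of $C$ that preserve $\mathcal{F}_{v}$ for all $v\in W''$. By Step 3, each leaf is a closed submanifold, namely the product of $\R^{d}$ and a torus. Hence $H$ is a compact Lie group. A Killing field $Z$ in its Lie algebra satisfies $Z(x)\in\nu_{v}$ for all $v\in W''\cap S_{x}\widetilde{M}$. For $x\in p(W'')$ these vectors $v$ span the tangent space, so $\mathfrak{h}Z(x)=0$. As $Z$ is tangent to $C$, which has no Euclidean factor, $Z$ vanishes on an open set. So $Z=0$, and $H$ is finite.

By (\ref{eq:closing}), the translation vector of $h$, divided by $j$, is within $1/j$ of the Euclidean component of a vector in $W'$. Choose $d$ vectors in $W$ with linearly independent Euclidean components. Apply Step 2 to a small neighborhood of each, with $j_{0}$ large. We obtain $d$ elements of $\Gamma'$ with independent translation vectors, and suitable powers of them act trivially on $C$. The quotient of $\widetilde{M}$ by the group generated by these powers is the product of a flat torus and $C$. It is compact, so it is a finite cover of $M$.
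\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Proof of Theorem \ref{thm:group}}

We use the subdivision idea of \cite{BuG} and \cite{LS}, but apply it only to geodesics that are shortest in their homotopy classes. This removes any need for the subdivision points to form secure pairs.

\begin{proof}
Let $P$ be a finite blocking set for $(x,y)$, and put $E=P\cup\{x,y\}$. Let $D$ be the diameter of $M$, and let $\delta\in(0,D]$ be a lower bound for the lengths of geodesics between points of $E$. For $a,b\in E$, let $N_{ab}(T)$ be the number of homotopy classes of paths from $a$ to $b$ that contain a path of length at most $T$. Put $N(T)=\sum_{a,b\in E}N_{ab}(T)$. Concatenation with fixed paths gives $N_{ab}(T)\le N_{xy}(T+2D)$.

In each class counted by $N_{xy}(T)$, other than that of a constant path, choose a shortest geodesic $\sigma$. Cut $\sigma$ at every passage through $E$. Since $\sigma$ meets $P$, this produces $k$ pieces, where $2\le k\le T/\delta$. One piece has length at most $T/k$. It lifts to a proper subsegment of a minimizing geodesic in $\widetilde{M}$. So it is the unique shortest path in its homotopy class, and it is determined by that class. In turn, $\sigma$ is determined by this piece, its position among the pieces, and $k$. Hence
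\[
N_{xy}(T)\le1+\sum_{2\le k\le T/\delta}kN(T/k).
\]
For $T\ge4D$ we have $T+2D\le3T/2$, and therefore
\begin{equation}\label{eq:recursion}
N(T)\le|E|^{2}\Bigl(1+\sum_{2\le k\le3T/(2\delta)}kN\bigl(\tfrac{3T}{2k}\bigr)\Bigr).
\end{equation}

Choose $\theta$ so large that $|E|^{2}\sum_{k\ge2}k\,(3/(2k))^{\theta}\le1/2$. Then choose $C\ge2|E|^{2}\delta^{-\theta}$ such that $N(T)\le CT^{\theta}$ on $[\delta,4D]$. By (\ref{eq:recursion}), if this bound holds on $[\delta,T_{0}]$ with $T_{0}\ge4D$, it holds on $[\delta,4T_{0}/3]$. So it holds for all $T\ge\delta$.

Thus $\pi_{1}(M)$ has polynomial growth, and it is virtually nilpotent by Gromov's theorem \cite{Gr}. The last assertion follows from N. Lebedeva's theorem \cite{Le} that a closed manifold without conjugate points whose fundamental group has polynomial growth is flat.
\end{proof}

\end{document}
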